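\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\R{\mathbb R} \def\C{\mathbb C} \def\Z{\mathbb Z} \def\Q{\mathbb Q}
\def\Qb{\bar{\mathbb Q}} \def\Gm{\mathbb G_m}
\def\V{\mathbb V} \def\E{\mathbb E}
\def\cO{\mathcal O} \def\cU{\mathcal U} \def\cD{\mathcal D}
\def\fg{\mathfrak g}
\def\tor{\mathrm{tor}} \def\e{\varepsilon}
\DeclareMathOperator{\reg}{reg} \DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord} \DeclareMathOperator{\Tr}{Tr}
\def\secref#1{\S\ref{#1}}

\begin{document}

\title{A relative Manin--Mumford theorem for $K_2$ of curves}
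\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $\xi$ be a class in $K_2$ of a family of curves over a variety
  $S/\Qb$ of any dimension. We prove that if $\xi$ is torsion on a
  Zariski dense set of fibres, then a multiple of $\xi$ has the same
  regulator as $\sum\{u_i,f_i\}$, where the $u_i$ are algebraically
  independent functions on $S$. The main step is a polynomial bound for
  the order of a torsion value of $\xi$ in terms of the order of its
  tame symbols. It uses no height estimates.

  We also prove a specialization theorem for $K_2$ in one-parameter
  families, valid at all but finitely many algebraic points. As an
  application of the main theorem we obtain a finiteness statement for
  curves of given degree in $\Gm^2$ on which $\{x,y\}$ is torsion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notations}

We regard $\Qb$ as a subfield of $\C$ and write $K_2$ additively. Let
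$f,g$ be units on a Zariski open subset $U$ of a smooth projective
connected complex curve $C$. The \emph{regulator}
$\reg\{f,g\}\in H^1(U,\C^*)$ assigns to a loop $\gamma$ based at $x_0$
the number
\begin{equation}
  \exp\frac1{2\pi i}\Big(\int_\gamma\log f\,\dlog g
  -\log g(x_0)\int_\gamma\dlog f\Big).
\end{equation}
This defines a homomorphism from $K_2(\C(C))$ to the union of the groups
$H^1(U,\C^*)$, see \cite{beilinson,deligne:symbole}. On a small loop
around a point of $C$ the regulator equals the tame symbol at that
point. For a constant $a$ we have
\begin{equation}\label{eq:reg-const}
  \reg\{a,f\}=a^{[f]},\qquad [f]:=\tfrac1{2\pi i}\dlog f\in H^1(U,\Z).
\end{equation}

A \emph{family} consists of the following data over $\Qb$: a smooth
irreducible affine variety $S$; a smooth projective morphism $C\to S$
whose fibres are connected curves; a non-empty union $D\subset C$ of
disjoint sections, with complement $\pi:U\to S$; and a finite sum
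$\xi=\sum\{f_a,g_a\}$ with $f_a,g_a\in\cO(U)^*$. Any element of $K_2$ of
the function field of a fibration in curves takes this form over an
\'etale cover of an open subset of the base. We set
$\dlog\xi:=\sum\dlog f_a\wedge\dlog g_a$.

Let $\Lambda_D$ be the lattice of divisors of fibre degree zero
supported on $D$. By Weil reciprocity the tame symbols of $\xi$ along
$D$ form a morphism
\begin{equation}
  \tau:S\to T_D:=\Lambda_D\otimes\Gm.
\end{equation}
For $t\in S(\C)$ we write $\xi_t$ for the restriction of $\xi$ to the
fibre and $\rho(t):=\reg\xi_t$. We denote by $S^\tor$ the set of
$t\in S(\Qb)$ for which $\xi_t$ is torsion in $K_2(\Qb(C_t))$. For such
$t$ we let $M(t)$ be the order of $\xi_t$ and $N(t)$ the order of
$\tau(t)$, so that $N(t)$ divides $M(t)$.

We fix a number field $K_0$ over which the family is defined. The letter
$c$ stands for positive constants depending only on the family, not
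necessarily the same at each occurrence.

\subsection{Results for general families}

The relative Manin--Mumford problem for $K_2$ asks when $S^\tor$ can be
Zariski dense in $S$. There is one evident way for this to happen. If
$\xi=\sum\{u_i,f_i\}$ with algebraically independent functions $u_i$ on
$S$, then $\xi_t$ is torsion whenever all the $u_i(t)$ are roots of
unity, and these points are dense. Our main result says that, as far as
the regulator can tell, there is no other way.

\begin{Thm}\label{thm:main}
  Suppose that $S^\tor$ is Zariski dense in $S$. Then after shrinking
  $S$ there exist integers $m\ge1$ and $r\ge0$, algebraically
  independent $u_1,\ldots,u_r\in\cO(S)^*$, and
  $f_1,\ldots,f_r\in\cO(U)^*$ with linearly independent divisors, such
  that
  \begin{equation}\label{eq:main}
    m\xi-\sum_{i=1}^r\{u_i,f_i\}
  \end{equation}
  has trivial regulator on every fibre. In particular
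  $m\dlog\xi-\sum\dlog u_i\wedge\dlog f_i$ is the pullback of a form on
  $S$.
\end{Thm}

The corresponding statement for tuples of units on $S$ is Laurent's
theorem \cite{laurent}. For sections of abelian schemes it is the
theorem of Gao and Habegger \cite{gh}, which followed the work of Masser
and Zannier \cite{mz} over curves. The regulator $\rho$ is a higher
normal function, and the non-density of its torsion values outside the
situation of Theorem~\ref{thm:main} belongs to Klingler's Zilber--Pink
conjecture for variations of mixed Hodge structure \cite{klingler}.

In that generality the locus of torsion of a fixed order is known to be
algebraic \cite{bps}. Positive-dimensional atypical components are
controlled by Baldi and Urbanik \cite{bu}, see also Kerr and Tayou
\cite{kt}, but these results do not address isolated points of growing
order. The recent Zilber--Pink theorems for abelian varieties \cite{oai}
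and for curves in $Y(1)^3$ \cite{papas} concern other ambient spaces. We
do not know of an earlier result covering Theorem~\ref{thm:main}.

\begin{Rem}
  We treat the points where $\xi_t$ itself is torsion, because this
  condition is preserved by Galois conjugation. We prove nothing about
  points where only the complex regulator is assumed to be torsion. Nor
  do we prove that the restrictions of~\eqref{eq:main} to the fibres
  over $\Qb$ vanish in $K_2$; this would follow from the conjectural
  injectivity of the regulator.
\end{Rem}

The arithmetic content of Theorem~\ref{thm:main} is the following
estimate.

\begin{Thm}\label{thm:order}
  For every $t\in S^\tor$ we have $M(t)\le c\,N(t)^c$.
\end{Thm}

In particular, if $\xi$ has trivial tame symbols then its torsion values
have bounded order, whatever the degree of $t$.

Over a curve Theorem~\ref{thm:main} becomes a finiteness statement.

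\begin{Cor}\label{cor:curve}
  Let $\dim S=1$. Then $S^\tor$ is finite unless $\dlog\xi$ is a
  rational multiple of $\dlog u\wedge\dlog f$ for some rational
  functions $u$ on $S$ and $f$ on $C$.
\end{Cor}

For classes with trivial tame symbols we can treat all linear
combinations at once. The result is an analogue of Silverman's
specialization theorem \cite{silverman}, with a finite exceptional set
in place of a set of bounded height. Independence results for particular
families, based on the asymptotics of the regulator, are due to
Dokchitser, de Jeu and Zagier \cite{djz} and to Liu and de Jeu
\cite{ldj}.

\begin{Thm}\label{thm:specialization}
  Let $\dim S=1$ and let $\xi_1,\ldots,\xi_n$ be classes as above with
  trivial tame symbols. Suppose that the forms $\dlog\xi_i$ are linearly
  independent over $\Q$. Then $\xi_{1,t},\ldots,\xi_{n,t}$ are linearly
  independent in $K_2(\Qb(C_t))\otimes\Q$ for all but finitely many
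  $t\in S(\Qb)$.
\end{Thm}

\subsection{Results for curves in $\Gm^2$}

A natural family of large dimension is formed by the plane curves of a
given degree, with the symbol of the two coordinates.

\begin{Def}[$K_2$-Lagrangian curves]
  An irreducible curve $X\subset\Gm^2$ over $\Qb$ is
  \emph{$K_2$-Lagrangian} if $\{x,y\}$ is torsion in $K_2(\Qb(X))$. The
  \emph{unit rank} of $X$ is the rank of the group of units on its
  normalization, modulo constants.
\end{Def}

Such curves arise as factors of $A$-polynomials of $3$-manifolds
\cite{ccgls,gm} and as the quantizable curves of \cite{gs}. If $X$ is
not a coset of a subtorus then $x$ and $y$ already give unit rank at
least two.

\begin{Cor}\label{cor:lagrangian}
  Let $d,r\ge1$. The $K_2$-Lagrangian curves of degree $d$ and unit rank
  at most $r$ lie in a subvariety of dimension at most $r$ of the space
  of plane curves of degree $d$. Up to translation by torsion points,
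  only finitely many $K_2$-Lagrangian curves of degree $d$ have unit
  rank two.
\end{Cor}

\subsection{Overview of the proof}

We use the strategy of Pila and Zannier \cite{pz}. A point of $S^\tor$
gives a rational value of $\nu=\frac1{2\pi i}\log\rho$ with denominator
$M(t)$, and we count the values coming from its conjugates. In the
abelian case a height bound is available at this stage. We have no such
bound, and three things have to be supplied:
\begin{enumerate}
\item a lower bound for the number of conjugates by a power of $M(t)$;
\item an upper bound for the size of the rational values;
\item a description of the semialgebraic arcs among the real values of
  $\nu$.
\end{enumerate}
We discuss the first in~\secref{sec:ov-order} and the other two
in~\secref{sec:ov-count}.

\subsubsection{Bounding the order}\label{sec:ov-order}

The tame symbols alone provide about $\varphi(N(t))$ conjugates, so the
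first item follows from Theorem~\ref{thm:order}. To prove that theorem
we fix the value of $\tau$ and conjugate over the cyclotomic field it
generates. The conjugates stay in the locus where $\rho$ is unitary. In
one fibre of $\tau$ this locus is rigid, since a holomorphic differential
with real periods vanishes. By o-minimality it has a bounded number of
components, uniformly in the fibre. This lets us replace $t$ by a point
whose field $K$ has bounded degree over $\Q(\mu_{N(t)})$.

Suslin's theorem \cite{suslin} then produces a point of order
$M(t)/N(t)$ on the Jacobian, on which $\Gal(\Qb/K)$ acts by the
\emph{inverse} of the cyclotomic character. This character has the wrong
Hodge--Tate weight. Hence the $\ell$-part of the order is bounded by a
power of the ramification index of $K$ at $\ell$. The first step is what
makes the product of these local bounds polynomial in $N(t)$.

\subsubsection{Counting}\label{sec:ov-count}

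The real values of $\nu$ form a definable set which is finite over a
compact torus, and the conjugates of $\tau(t)$ equidistribute in that
torus. We may therefore count over any small ball we like. We choose one
over which the set is bounded and, apart from a contribution from a
proper subvariety of $S$, free of semialgebraic arcs. Its existence
follows from the Ax--Schanuel theorem for mixed period maps
\cite{chiu,gk}.

Two of these devices are used by Binyamini \cite{binyamini} for special
points of $Y(1)^n$: freezing some coordinates and conjugating over a
field containing them, with estimates uniform in the section; and
confining the count to a compact region by equidistribution.

\section{Auxiliary results}

\subsection{The regulator as a normal function}\label{sec:normal}

Let $\V:=R^1\pi_*\Z(2)$. We identify its fibres with $H^1(U_t,\Z)$ and
denote their rank by $b$. The weights of $\V$ lie in $\{-3,-2\}$. We have
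$F^0\V=0$, and $F^{-1}\V_t$ is the space of differentials on $C_t$ with
at most simple poles on $D_t$. Evaluation on small loops gives a map
$\res:\V\to\Lambda_D$.

The section $\rho$ of $\V_\C/\V$ is the class of an extension
\begin{equation}
  0\to\V\to\E\to\Z(0)\to0
\end{equation}
of admissible graded-polarizable variations of mixed Hodge structure.
Indeed, rationally it is obtained by pushing forward the products of the
Kummer extensions of $f_a$ and $g_a$ as mixed Hodge modules
\cite{saito}. Locally we may write $\E=\Z^b\oplus\Z$. Then $F^0\E$ is the
line spanned by $(\nu(t),1)$, where $\nu$ is holomorphic and
\begin{equation}\label{eq:nu}
  \rho=\exp(2\pi i\nu),\qquad \tau=\exp(2\pi i\res\nu).
\end{equation}

\emph{Definable} will always refer to $\R_{\mathrm{an},\exp}$, which is
o-minimal and has analytic cell decomposition \cite{vddm}. There is a
finite cover of $S(\C)$ by simply connected definable open sets
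$\cU_\alpha$ carrying definable branches $\nu_\alpha:\cU_\alpha\to\C^b$
\cite{bbkt}. Concretely, on a sector at infinity $\nu$ is a polynomial
in the logarithms of the coordinates, with coefficients holomorphic in
roots of the coordinates.

For a tangent vector $v$ at $t$, contract $\dlog\xi$ with a lift of $v$
and restrict to $U_t$. The result $\theta(v)$ does not depend on the
lift. Taking lifts tangent to $D$ shows that it lies in $F^{-1}\V_t$.
The regulator is the holonomy of a line bundle on $U$ with curvature
$\pm\frac1{2\pi i}\dlog\xi$ \cite{deligne:symbole}, so
\begin{equation}\label{eq:dnu}
  d\nu(v)=\pm(2\pi i)^{-2}\,\theta(v)\in F^{-1}\V_t.
\end{equation}
The map $\theta$ is algebraic and defined over $K_0$. It vanishes
identically if and only if $\dlog\xi$ is a section of $\pi^*\Omega^2_S$.
Since $\dlog\xi$ is closed, this means that it is a pullback from $S$.

\subsection{The unitary locus}

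Let $R\subset S(\C)$ be the definable set where $\rho$ is unitary, that
is, where $\nu$ is real. It contains $S^\tor$.

For $t\in S(\C)$ and $\lambda\in\Lambda_D\otimes\R$ there is a unique
real class $\beta_t(\lambda)\in F^{-1}\V_t$ with
$\res\beta_t(\lambda)=\lambda$. This is the classical normalization of
differentials of the third kind. In particular $\beta_t(0)=0$. If
$\beta_t(\lambda)$ is integral then $\lambda$ is principal on $C_t$,
being the divisor of $\exp(2\pi i\int\beta_t(\lambda))$.
By~\eqref{eq:dnu}, along any $C^1$ path $t(s)$ in $R$ we have
\begin{equation}\label{eq:path}
  \frac{d\nu}{ds}=\beta_{t(s)}\Big(\res\frac{d\nu}{ds}\Big).
\end{equation}

When $\theta$ has constant rank, its kernel is an algebraic foliation of
$S$ defined over $K_0$, given locally by the fibres of $\nu$. A
\emph{leaf} will mean a leaf of this foliation. We fix a closed
embedding of $S$ in an affine space over $K_0$.

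\begin{Lem}\label{lem:fibres}
  For $w\in T_D(\C)$ put $R_w:=R\cap\tau^{-1}(w)$.
  \begin{enumerate}
  \item Each $\nu_\alpha$ takes finitely many values on
    $R_w\cap\cU_\alpha$.
  \item Suppose that $\theta$ has constant rank. Then $R_w$ is a union of
    at most $c$ leaves. Each of them is a closed algebraic subvariety of
    $S$, and meets any affine subspace in at most $c$ connected
    components.
  \end{enumerate}
\end{Lem}

\begin{proof}
  The definable set $R_w\cap\cU_\alpha$ has finitely many components,
  each connected by piecewise $C^1$ paths. Along such a path $\res\nu$
  is constant by~\eqref{eq:nu}, so $\nu$ is constant by~\eqref{eq:path}.
  This proves (1).

  Membership in $R_w$ depends only on the value of $\nu_\alpha$, so
  $R_w\cap\cU_\alpha$ is a finite union of fibres of $\nu_\alpha$. In
  the constant rank case $R_w$ is therefore a closed complex submanifold
  whose components are leaves. They are definable, hence algebraic by
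  the definable Chow theorem of Peterzil and Starchenko \cite{ps}.
  Finally, the sets $R_w\cap H$, with $H$ an affine subspace, form a
  definable family. Their number of components is thus bounded
  independently of $w$ and $H$. Each leaf in $R_w$ is open and closed in
  $R_w$, so both bounds follow.
\end{proof}

\subsection{Galois action on torsion values}

Let $\mathbb H_M:=R^1\pi_*\mu_M\otimes\mu_M$, a finite \'etale group
scheme over $S$ defined over $K_0$. The comparison isomorphism taking
the Kummer class of $f$ to $[f]$ identifies the associated local system
with the $M$-torsion of $H^1(U_t,\C^*)$.

\begin{Lem}\label{lem:suslin}
  Let $t\in S^\tor$ and $M=M(t)$. Then $\rho(t)$ has order exactly $M$.
  For $\sigma\in\Gal(\Qb/K_0)$ we have $\sigma t\in S^\tor$, and
  $\rho(\sigma t)=\sigma(\rho(t))$ as points of $\mathbb H_M$.
\end{Lem}

\begin{proof}
  Let $\zeta$ be a primitive $M$-th root of unity. By Suslin's theorem
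  \cite{suslin}, in a field containing $\zeta$ every element of $K_2$
  killed by $M$ has the form $\{\zeta,f\}$. Write $\xi_t=\{\zeta,f\}$.
  The tame symbols at points of $U_t$ are trivial, so the orders of $f$
  there are divisible by $M$. Thus $f$ defines a class in
  $H^1(U_t,\mu_M)$, and $\rho(t)=f\otimes\zeta$ by~\eqref{eq:reg-const}.
  Applying $\sigma$ gives $\xi_{\sigma t}=\{\sigma\zeta,\sigma f\}$,
  which proves the second assertion.

  Suppose that $\rho(t)^j=1$ and let $M_1$ be the order of $\zeta^j$.
  Then $[f]$ is divisible by $M_1$. So $f$ is an $M_1$-th power, and
  $j\xi_t=\{\zeta^j,f\}=0$.
\end{proof}

\subsection{Torsion points with inverse cyclotomic action}

We write $\chi$ for the cyclotomic character and $\breve\Q_\ell$ for the
completed maximal unramified extension of $\Q_\ell$. The following
estimate is proved in Appendix~\ref{appendix}.

\begin{Prop}\label{prop:local}
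  Let $L/\breve\Q_\ell$ be an extension of degree $e$ and let $A$ be an
  abelian variety over $L$ with semistable reduction. Suppose that
  $P\in A(\bar L)$ has order $\ell^a>1$ and that
  $\sigma P=\chi(\sigma)^{-1}P$ for all $\sigma\in\Gal(\bar L/L)$. Then
  \begin{equation}
    \ell\le2e+1,\qquad \ell^a\le(3e)^{15}.
  \end{equation}
\end{Prop}

\subsection{Equidistribution and counting}\label{sec:counting}

Let $T$ be a split torus and $T^1$ the maximal compact subgroup of
$T(\C)$. Let $w_n$ be torsion points of $T$ such that each proper
algebraic subgroup contains only finitely many terms of the sequence.
Then the orbits of $w_n$ under $\Gal(\Qb/K_0)$ equidistribute in $T^1$
for the Haar measure. This is an elementary case of Bilu's theorem
\cite{bilu}. Over $K_0$ it follows from Weyl's criterion, since the mean
of the $K_0$-conjugates of a root of unity tends to zero as the order
grows.

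We use the Pila--Wilkie theorem \cite{pw} in the following form. A
definable subset of $\R^b$ containing no semialgebraic arc has
$O_\e(H^\e)$ rational points of height at most $H$, for every $\e>0$.

\section{Semialgebraic arcs in the unitary locus}

We call a family \emph{reduced} if $\tau$ maps $S$ dominantly to a
subtorus $T\subset T_D$, and no non-zero element of the cocharacter
lattice $\Lambda\subset\Lambda_D$ of $T$ is a principal divisor on the
generic fibre. In this section we construct the sets to which the
counting theorem will be applied.

\begin{Thm}\label{thm:sheets}
  Suppose that the family is reduced and $\dim T>0$. Then there exist a
  non-empty open set $\Omega\subset T^1$, a proper closed subvariety
  $Z\subset S$ defined over $K_0$, and finitely many bounded definable
  sets $Y_j\subset\R^b$ containing no semialgebraic arc, with the
  following property. If $t\in R\cap\cU_\alpha$, $t\notin Z$ and
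  $\tau(t)\in\Omega$, then $\nu_\alpha(t)$ lies in some $Y_j$.
\end{Thm}

We deduce this from a statement of Ax--Lindemann type, which is proved
in~\secref{sec:orbit} and~\secref{sec:as}.

\begin{Lem}\label{lem:al}
  Let $Y$ be a semialgebraic arc in $\nu_\alpha(R\cap\cU_\alpha)$. Then
  there are a point $y\in Y$ and a non-zero subspace $L\subset\Q^b$ such
  that some neighbourhood of $y$ in $y+L_\R$ lies in
  $\nu_\alpha(R\cap\cU_\alpha)$ and contains a subarc of $Y$ around $y$.
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{thm:sheets}]
  We identify $T^1$ with $\Lambda_\R/\Lambda$. By
  Lemma~\ref{lem:fibres}(1) each of the definable sets
  \begin{equation}
    \{(\tau(t),\nu_\alpha(t)):t\in R\cap\cU_\alpha\}\subset T^1\times\R^b
  \end{equation}
  has finite fibres over $T^1$. By cell decomposition there is a ball
  $\Omega\subset T^1$ over which each of them is a finite disjoint union
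  of graphs of bounded analytic maps $\phi:\Omega\to\R^b$. We call the
  sets $\phi(\Omega)$ the \emph{sheets}. Note that $\res\circ\,d\phi$ is
  the identity of $\Lambda_\R$.

  Partition $R\cap\cU_\alpha$ into finitely many definable analytic
  manifolds on which $\tau$ has constant rank. Those on which the rank
  is less than $\dim T$ have nowhere dense image, and we shrink $\Omega$
  to avoid these images. Then~\eqref{eq:path} gives
  \begin{equation}\label{eq:dphi}
    d\phi_{\tau(t)}=\beta_t|_{\Lambda_\R}
    \qquad\text{whenever }\tau(t)\in\Omega,\ \nu_\alpha(t)=\phi(\tau(t)).
  \end{equation}

  Call a sheet \emph{degenerate} if $d\phi(\lambda)=v$ identically on
  $\Omega$ for some non-zero $\lambda\in\Lambda$ and some $v\in\Z^b$.
  By~\eqref{eq:dphi}, $\lambda$ is then principal on $C_t$ for every $t$
  belonging to this sheet. This is a closed condition on $t$, defined
  over $K_0$. It does not hold identically, because the family is
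  reduced. We let $Z$ be the union of these loci, one for each
  degenerate sheet.

  Now take a non-degenerate sheet. Let $B\subset\Omega$ be the set of $w$
  such that $\phi(w)$ lies on an open line segment contained in the
  sheet. This set is definable. Apply Lemma~\ref{lem:al} to such a
  segment. The graphs are disjoint, so by continuity a neighbourhood of
  $y$ in $y+L_\R$ lies in the same sheet. Choose a non-zero
  $v\in L\cap\Z^b$ and set $\lambda=\res v$. Since $v$ is tangent to the
  sheet, we have $\lambda\in\Lambda\setminus\{0\}$ and
  $d\phi(\lambda)=v$ along a subsegment. By analyticity the equality
  holds along the whole segment, and hence at $w$.

  Thus $B$ lies in the union of the countably many sets
  $\{d\phi(\lambda)=v\}$, each a proper analytic subset of $\Omega$. So
  $B$ has measure zero and, being definable, is nowhere dense. Shrink
  $\Omega$ to a ball avoiding $B$ for every non-degenerate sheet. The
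  restrictions of these sheets contain no line segment. By
  Lemma~\ref{lem:al} they contain no semialgebraic arc, and we take them
  as the sets $Y_j$.
\end{proof}

\subsection{The monodromy orbit of a real value}\label{sec:orbit}

We begin the proof of Lemma~\ref{lem:al} and write $\nu=\nu_\alpha$. By
definable choice, after shortening $Y$ we can lift it to an analytic arc
$t(s)$ in $R\cap\cU_\alpha$. The Zariski closure of this arc in $S_\C$
is irreducible, and does not change on passing to a subarc. Let $S'$ be a
smooth Zariski open subset of the closure on which $\theta|_{TS'}$ has
constant rank $\kappa$. We may assume that the arc lies in $S'$. Then
$\kappa\ge1$, as $\nu$ is not constant on it. Fix a point $t_1$ of the
arc and put $y=\nu(t_1)$.

Let $G$ be the connected algebraic monodromy group of $\E|_{S'}$ at
$t_1$, and $\fg$ its Lie algebra. They are defined over $\Q$. We use two
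consequences of the theorem of the fixed part, due to Andr\'e
\cite{andre}. First, $\fg$ is a mixed Hodge substructure of
$\operatorname{End}\E_{t_1}$. Second, the lifted period map of $S'$ takes
values in the orbit $\check\cD$ of the Hodge filtration at $t_1$ under
$G(\C)$. The group $G$ acts on $\C^b=\C^b\times\{1\}$ by affine maps, and
near $t_1$ the map $\nu|_{S'}$ takes values in $O:=G(\C)\cdot y$.

We claim that $O=y+L_\C$ for a subspace $L\subset\Q^b$. The vector
$(y,1)$ is real and lies in $F^0$. Hence
\begin{equation}
  \fg_\R\to\E_{t_1,\R},\qquad X\mapsto X(y,1)
\end{equation}
is a morphism of real mixed Hodge structures. Its image lies in
$\V=W_{-2}\E$, so by strictness it equals the image of $W_{-2}\fg_\R$.
An element $X$ of $W_{-2}\fg$ kills $\V$, because $W_{-4}\E=0$. So
$\exp X$ acts as translation by $X(0,1)$. Put
$L:=W_{-2}\fg\cdot(0,1)$. Then $y+L_\C\subset O$, and $L_\C$ is the
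tangent space of $O$ at $y$. Since $O$ is irreducible, the claim follows.

\subsection{Application of the Ax--Schanuel theorem}\label{sec:as}

We need the following case of the Ax--Schanuel theorem for admissible
graded-polarizable integral variations of mixed Hodge structure.

\begin{Thm*}[\cite{chiu,gk}]
  Let $W\subset\check\cD$ be an algebraic subvariety. Let $A$ be an
  irreducible analytic component of its preimage in the universal cover
  of $S'$. If the image of $A$ is Zariski dense in $S'$, then
  $\dim A\le\dim S'-\operatorname{codim}W$.
\end{Thm*}

Let $Y_\C$ be the Zariski closure of $Y$ in $O$, a complex curve. Let $W$
be its preimage under the map $\check\cD\to O$ which remembers only
$F^0$. This is an equivariant map of homogeneous spaces, so $W$ has
codimension $\dim O-1$.

Near $t_1$ the map $\nu|_{S'}$ is a submersion onto a complex manifold
of dimension $\kappa$. This manifold contains a subarc of $Y$, and
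therefore its complexification. So the preimage of $W$ has a component
$A$ of dimension at least $\dim S'-\kappa+1$ containing a subarc of
$t(s)$. The image of $A$ is Zariski dense, and the theorem gives
$\kappa\ge\dim O$.

It follows that $\nu|_{S'}$ is a submersion to $y+L_\C$ at $t_1$, and
that $L\ne0$. Every point of $y+L_\R$ near $y$ is thus of the form
$\nu(t)$ with $t\in\cU_\alpha$. Such a $t$ lies in $R$ by definition.
This proves Lemma~\ref{lem:al}.

\section{Proofs of the main results}

We first prove Theorem~\ref{thm:order} and use it to prove
Theorem~\ref{thm:main}. We then turn to the corollaries and to
Theorem~\ref{thm:specialization}.

\subsection{Proof of Theorem~\ref{thm:order}}

By Noetherian induction we may shrink $S$, and so assume that $\theta$
has constant rank. Let $t\in S^\tor$ and write $M=M(t)$, $N=N(t)$ and
$w=\tau(t)$. By Lemma~\ref{lem:fibres} the leaf $\Sigma$ through $t$ is a
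closed algebraic subvariety contained in $R_w$.

Let $\sigma$ be an automorphism of $\C$ over $K_0(\mu_N)$. Then
$\sigma\Sigma$ is a closed connected integral manifold of the foliation
of full dimension, so it is the leaf through $\sigma t$. Now $\sigma t$
lies in $S^\tor$ and $\tau(\sigma t)=w$. Thus $\sigma\Sigma$ is one of
the at most $c$ leaves in $R_w$, and $\Sigma$ is defined over an
extension $K_1$ of $K_0(\mu_N)$ of degree at most $c$. Choose an affine
subspace over $K_1$ meeting $\Sigma$ in a finite non-empty set. This set
has at most $c$ points. We obtain a field $K\supset K_1$ and a point
$t'\in\Sigma(K)$ with
\begin{equation}\label{eq:degree}
  [K:\Q(\mu_N)]\le c.
\end{equation}
Let $J$ be the Jacobian of $C_{t'}$. Adjoining $J[15]$ to $K$
preserves~\eqref{eq:degree} and makes $J$ semistable at all finite
places.

On $\Sigma$ the regulator is flat, so by Lemma~\ref{lem:suslin} it is a
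section of $\mathbb H_M|_\Sigma$ of exact order $M$. A section of a
finite \'etale cover is algebraic. For $\sigma\in\Gal(\Qb/K)$ the
sections $\rho|_\Sigma$ and $\sigma(\rho|_\Sigma)$ agree at $\sigma t$,
again by Lemma~\ref{lem:suslin}. They are therefore equal, and
$\rho(t')$ is $K$-rational.

The class $\rho(t')^N$ has trivial residues and order $M/N$. It lies in
\begin{equation}
  H^1(C_{t'},\mu_M)\otimes\mu_M=J[M]\otimes\mu_M.
\end{equation}
Write it as $P\otimes\zeta$ with $\zeta$ a primitive $M$-th root of
unity. Then $P$ has order $M/N$, and $\sigma P=\chi(\sigma)^{-1}P$ for
all $\sigma\in\Gal(\Qb/K)$.

Let $\ell$ be a prime dividing $M/N$, and let $N_\ell$ be the $\ell$-part
of $N$. By~\eqref{eq:degree} the ramification indices of $K$ above $\ell$
are at most $cN_\ell$. Apply Proposition~\ref{prop:local} to the
$\ell$-primary part of $P$. Its first bound shows that either $\ell$
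divides $N$ or $\ell\le c$. Its second bound then gives
\begin{equation}
  M/N\le c\prod_{\ell\mid N}(cN_\ell)^{15}\le cN^c,
\end{equation}
since $N$ has at most $\log_2N$ prime factors.

\subsection{Proof of Theorem~\ref{thm:main}}

We first pass to a reduced family. The Zariski closure of $\tau(S)$ is
irreducible and has a dense set of torsion points. By Laurent's theorem
\cite{laurent} it is a torsion coset. Replacing $\xi$ by a multiple, we
may assume that it is a subtorus, with cocharacter lattice $\Lambda'$.

Let $\Lambda_0\subset\Lambda'$ be the sublattice of divisors having a
non-zero multiple which is principal on the generic fibre. It is
saturated, so $\Lambda'=\Lambda_0\oplus\Lambda$ for some $\Lambda$.
Choose a basis $\lambda_1,\ldots,\lambda_r$ of $\Lambda_0$ and let
$u_1,\ldots,u_r$ be the corresponding coordinates of $\tau$. They are
algebraically independent. After shrinking $S$ we can choose $m\ge1$ and
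$f_i\in\cO(U)^*$ with divisor $m\lambda_i$. The tame symbols of
\begin{equation}
  \xi':=m\xi-\sum\{u_i,f_i\}
\end{equation}
map $S$ dominantly to $T=\Lambda\otimes\Gm$, so $\xi'$ defines a reduced
family. If $\xi_t$ is torsion then the $u_i(t)$ are roots of unity, and
$\xi'_t$ is torsion as well. It is therefore enough to prove that in a
reduced family with $S^\tor$ dense, some power of $\rho$ is identically
trivial.

Suppose that $\dim T>0$, and take $\Omega$, $Z$ and $Y_j$ from
Theorem~\ref{thm:sheets}. Choose $t_n\in S^\tor$ such that every proper
closed subvariety defined over $K_0$ contains only finitely many terms.
For large $n$ no $K_0$-conjugate of $t_n$ lies in $Z$. Since $\tau$ is
dominant, we have $N_n:=N(t_n)\to\infty$, and the orbits of $\tau(t_n)$
equidistribute in $T^1$ by~\secref{sec:counting}. Hence the conjugates
of $t_n$ give $\gg\varphi(N_n)\gg N_n^{1/2}$ distinct values of $\tau$
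in $\Omega$.

By~\eqref{eq:nu}, points of $\cU_\alpha$ with distinct values of $\tau$
have distinct values of $\nu_\alpha$. So some $Y_j$ contains
$\gg N_n^{1/2}$ rational points with denominator dividing $M(t_n)$. Since
$Y_j$ is bounded, Theorem~\ref{thm:order} shows that their heights are at
most $cN_n^c$. For large $n$ this contradicts the Pila--Wilkie theorem.

Thus $\tau=1$. Shrink $S$ so that $\theta$ has constant rank. By
Lemma~\ref{lem:fibres} the set $R$ is a finite union of closed algebraic
leaves. It contains $S^\tor$, so one of these leaves is $S$. Then $\rho$
is flat. It has finite order at one point, and hence the same finite
order everywhere. This proves the first assertion of the theorem. The
second follows from~\eqref{eq:dnu} and the end of~\secref{sec:normal}.

\subsection{Proof of Corollary~\ref{cor:curve}}

An infinite subset of a curve is Zariski dense. In
Theorem~\ref{thm:main} we then have $r\le1$, and there are no non-zero
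$2$-forms on $S$.

\subsection{Proof of Corollary~\ref{cor:lagrangian}}

Consider the Zariski closure of the set of curves in question, in the
projective space of polynomials of degree at most $d$. Take an
irreducible component. Over an \'etale cover $S$ of a dense open subset
of it, the normalizations of the curves $\{P_t=0\}\subset\Gm^2$ form a
family $U\to S$. We take $\xi=\{x,y\}$, so that $S^\tor$ is dense.

The map $\theta$ is injective. Indeed, $\dlog x\wedge\dlog y$ is
non-degenerate, so $\theta(v)=0$ means that the first-order deformation
along $v$ is tangent to the curve. Then $P_t$ divides $\partial_vP_t$.
By degrees the two are proportional, and $v=0$.

On the other hand, by Theorem~\ref{thm:main} we have
$m\theta=\sum_{i=1}^{r'}\dlog u_i\otimes\dlog f_i$ for some $r'$, so
$\dim S\le r'$. The $f_i$ restrict to independent units on every fibre,
and some fibre has unit rank at most $r$. Hence $r'\le r$, which proves
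the first assertion.

The set of $K_2$-Lagrangian curves of degree $d$ and unit rank two is
stable under torsion translations. Its closure is therefore stable under
$\Gm^2$, and has dimension at most two. A curve of unit rank two is not
a coset, so its orbit has dimension two. Thus only finitely many orbits
occur.

Finally, suppose that $X$ and its translate by $(a,b)$ both belong to the
set. Comparing the tame symbols of $\{x,y\}$ and $\{ax,by\}$ shows that
$a^{\ord y}b^{-\ord x}$ is a root of unity at every place of $\Qb(X)$.
The vectors $(\ord x,\ord y)$ span $\Q^2$, as $X$ is not a coset. So $a$
and $b$ are roots of unity.

\subsection{Proof of Theorem~\ref{thm:specialization}}

For non-zero $a\in\Z^n$ put $\xi_a=\sum a_i\xi_i$, and let $R(a)$ be its
unitary locus. Since $\dlog\xi_a\ne0$, the corresponding map $\nu$ is
non-constant, so its fibres are discrete. By Lemma~\ref{lem:fibres}(1)
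the definable set $R(a)$ is discrete, hence finite. These sets belong to
the definable family $\{\sum a_i\operatorname{Im}\nu_i=0\}$ with
$a\in\R^n$, so $\#R(a)\le c$. If $\xi_{a,t}$ is torsion then all
conjugates of $t$ lie in $R(a)$. Thus the exceptional points satisfy
$[K_0(t):K_0]\le c$.

For points of bounded degree we use the open image theorem of Cadoret
and Tamagawa.

\begin{Thm*}[\cite{ct}]
  Let $S$ be a smooth geometrically connected curve over a number field,
  with a continuous $\ell$-adic representation of $\pi_1(S)$. Suppose
  that the image of the geometric fundamental group has perfect Lie
  algebra. Then for all but finitely many closed points of bounded
  degree, the image of the decomposition group is open in the image of
  $\pi_1(S)$.
\end{Thm*}

Let $V$ be the $\ell$-adic local system with fibres
$H^1(C_t,\Q_\ell(2))$. After a finite \'etale base change its geometric
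monodromy group is connected, and it is semisimple \cite{deligne:hodge}.
Let $V_0\subset V$ be the geometrically constant part, and $V':=V/V_0$.

Cup products of Kummer classes attach to $\xi_a$ a class in
$H^2(U,\Q_\ell(2))$. The fibres of $U$ are affine, so this gives a class
in $H^1(S,R^1\pi_*\Q_\ell(2))$. Since the tame symbols are trivial, it
comes from a unique $\gamma_a\in H^1(S,V)$. If $\xi_{a,t}$ is torsion
then $\gamma_a$ vanishes at $t$. To see this, note that over a suitable
number field $K$ its image in $H^1(K,H^1(U'_{\Qb},\Q_\ell(2)))$ vanishes
for some open $U'\subset C_t$. The group $H^1(K,V_t)$ injects into this
one, because $H^0(K,\Q_\ell(1))=0$.

A non-zero logarithmic form has non-zero cohomology class
\cite{deligne:hodge}, and $S$ is an affine curve. So the image of
$\gamma_a$ in $H^1(S_{\Qb},V)$ is non-zero. It is Galois invariant, while
$H^1(S_{\Qb},V_0)$ has negative weights. Hence the image of $\gamma_a$ in
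$H^1(S_{\Qb},V')$ is non-zero too.

The classes $\gamma_a$ define an extension $E$ of $\Q_\ell^n$ by $V'$.
Its geometric Lie algebra is an extension of a semisimple algebra by a
submodule of $(V')^n$. This submodule has no trivial quotient, so the
algebra is perfect. Outside a finite set, the points $t$ of degree at
most $c$ therefore have open image. If $\gamma_a$ vanished at such a
point, some vector of $E$ above $a$ would be fixed by an open subgroup of
$\pi_1(S)$. The class of $\gamma_a$ in $H^1(S_{\Qb},V')$ would vanish on a
finite \'etale cover, and hence on $S_{\Qb}$. This is a contradiction.

\appendix

\section{Proof of Proposition~\ref{prop:local}}\label{appendix}

The proposition is a version at finite level of the fact that the
Hodge--Tate weights of an abelian variety are $0$ and $1$. The methods
are those of Tate \cite{tate}, Fontaine \cite{fontaine} and Coleman
\cite{coleman}; we need to keep track of the ramification.

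Normalize the valuation of $\bar L$ by $v(\ell)=1$, and let $\bar\cO$ be
its ring of integers. Let $\delta$ be the valuation of the different of
$L/\breve\Q_\ell$. By \cite[III.6]{serre} we have
\begin{equation}\label{eq:different}
  \ell^\delta\le\ell\,[L:\breve\Q_\ell].
\end{equation}

\begin{Lem}\label{lem:tate}
  Suppose that $\mu_{\ell^2}\subset L$ and let $j\in\{-1,2\}$. If
  $y\in\bar L$ satisfies $\sigma y-\chi(\sigma)^jy\in\bar\cO$ for all
  $\sigma\in\Gal(\bar L/L)$, then $v(y)\ge-\delta-5$.
\end{Lem}

\begin{proof}
  Put $h=-v(y)$; we may assume that $h\ge4$. The image of $\chi$ is
  $1+\ell^s\Z_\ell$ for some $s\ge2$. For $n\ge s$ the field
  $L_n:=L(\mu_{\ell^n})$ has degree $\ell^{n-s}$ over $L$.

  The conjugates of $y$ over $\bigcup L_n$ are congruent to $y$ modulo
  $\bar\cO$. By Ax's theorem \cite{ax} there are $n\ge s$ and $z\in L_n$
  with $v(y-z)\ge-\ell/(\ell-1)^2\ge-2$. Choose $\sigma$ with
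  $v(\chi(\sigma)-1)=s$. Then
  \begin{equation*}
    \sigma z/z=\chi(\sigma)^j(1+x),\qquad v(x)\ge h-2.
  \end{equation*}
  Taking the norm to $L$ and then the logarithm gives
  \begin{equation*}
    j\ell^{n-s}\log\chi(\sigma)=-\Tr_{L_n/L}\log(1+x).
  \end{equation*}
  The left side has valuation at most $n+1$. The different of $L_n/L$ has
  valuation at least $n-1-\delta$, since $L_n$ contains $\mu_{\ell^n}$.
  By \cite[III.3]{serre}, the right side therefore has valuation at least
  $(h-2)+(n-1-\delta)-1$. Hence $h\le\delta+5$.
\end{proof}

\begin{Lem}\label{lem:flat}
  Suppose that $\mu_{\ell^2}\subset L$. Let $G$ be a finite flat
  commutative group scheme over $\cO_L$ such that $G(\bar L)$ is cyclic
  of order $\ell^a$, with Galois action $\chi^{-1}$. Then
  $a\le2\delta+6$.
\end{Lem}

\begin{proof}
  Let $G^\vee$ be the Cartier dual, on whose points the Galois action is
  $\chi^2$. Let $\psi:G\times G^\vee\to\Gm$ be the pairing. Choose
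  generators $P$ and $Q$ of the two groups of points. Then
  $\zeta=\psi(P,Q)$ is a primitive $\ell^a$-th root of unity.

  Evaluating the form $\dlog\psi$ at $(P,Q)$ gives an element
  \begin{equation*}
    (\alpha_Q,\alpha_P)\in(\omega_G\oplus\omega_{G^\vee})\otimes_{\cO_L}\bar\cO.
  \end{equation*}
  Here $\omega$ denotes the module of invariant differentials,
  $\alpha_Q=\dlog\psi(\cdot,Q)$ and $\alpha_P=\dlog\psi(P,\cdot)$. These
  depend additively and equivariantly on $Q$ and on $P$. So they are
  eigenvectors with characters $\chi^2$ and $\chi^{-1}$.

  The modules $\omega_G$ and $\omega_{G^\vee}$ are sums of cyclic torsion
  modules. After tensoring with $\bar\cO$ they embed equivariantly in a
  power of $\bar L/\bar\cO$. By Lemma~\ref{lem:tate}, the pair
  $(\alpha_Q,\alpha_P)$ is killed by any element of valuation
  $\delta+5$.

  Pullback along $(P,Q)$ is an $\bar\cO$-linear map taking this pair to
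  $\dlog\zeta\in\Omega^1_{\bar\cO/\cO_L}$. By
  \cite[Th\'eor\`eme~1]{fontaine}, an element killing $\dlog\zeta$ has
  valuation at least $a-\delta-1/(\ell-1)$. Hence
  $a-\delta-1\le\delta+5$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
  By the uniformization of semistable abelian varieties
  \cite[Chapter~III]{fc}, $A[\ell^a]$ has a Galois submodule which
  extends to a finite flat group scheme over $\cO_L$, with trivial
  action on the quotient. Let $\ell^k$ be the order of $P$ in the
  quotient. Then $\chi\equiv1\pmod{\ell^k}$, so $\varphi(\ell^k)\le e$
  and $\ell^k\le2e$. The schematic closure of the group generated by
  $\ell^kP$ is a finite flat group scheme $G$ of order $\ell^{a-k}$.

  If $k\ge1$ then $\ell\le e+1$. If $k=0$, consider the flat subgroup of
  $G$ of order $\ell$. By \cite[\S3.4]{raynaud} its Galois character is
  $\vartheta^i$ with $0\le i\le e$, where $\vartheta$ is the fundamental
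  tame character of order $\ell-1$. Modulo $\ell$ we have
  $\chi=\vartheta^e$, so $\ell-1$ divides $e+i$. In both cases
  $\ell\le2e+1$.

  Now apply Lemma~\ref{lem:flat} to $G$ over $L(\mu_{\ell^2})$. For this
  field~\eqref{eq:different} gives $\ell^\delta\le\ell^3e$, and so
  $\ell^{a-k}\le\ell^{12}e^2$. We conclude that
  $\ell^a\le2\ell^{12}e^3\le(3e)^{15}$.
\end{proof}

\end{document}
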